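\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\bP{\mathbb{P}}
\def\ii{\mathbf{i}}
\def\tq{\tilde q}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Cas}{Cas}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nb}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}

\numberwithin{equation}{section}

\begin{document}

\title[Enumerative meaning of quantum mirror curves]{Enumerative meaning of quantum mirror curves\\ for toric Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

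\begin{abstract}
We solve the connection problem for the quantized mirror curve of any smooth semi-projective toric Calabi-Yau threefold, near the large radius limit and for almost every $\hbar$. In the coordinates given by the quantum mirror map, the minors of the scattering matrix are quotients of convergent theta series, whose terms are the all-genus open Gromov-Witten partition functions at coupling $4\pi^2/\hbar$. It follows that the one-brane partition functions of the outer branes combine into a single entire solution of the quantized equation. A formula of this kind was conjectured by Mari\~no and Zakany.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a toric Calabi-Yau threefold whose fan is the cone over a regular unimodular triangulation $\cT$ of a lattice polygon $\Delta\subset\R^2$, and put $\cA=\Delta\cap\Z^2$. The mirror of $X$ is a conic bundle which degenerates over the \emph{mirror curve} $\sum_{w\in\cA}a_wz^w=0$ in $(\C^\times)^2$. For canonical bundles of toric Fano manifolds, Chan, Lau and Tseng \cite{CLT} showed that the coefficients $a_w$, written in the flat coordinates defined by periods, count holomorphic disks bounded by SYZ fibers. This was extended to all semi-projective toric Calabi-Yau orbifolds in \cite{CCLT}; see also \cite{RS}. The periods of the mirror thus have an enumerative meaning in genus zero.

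A threefold has open invariants of every genus, and these are expected to be governed by a quantization of the mirror curve \cite{ADKMV}. The quantized curve is a difference equation. For such an equation the role of periods is played by the connection coefficients, which describe how its WKB solutions continue from one end of the curve to the others. We compute these coefficients and show that they count bordered curves of all genera.

Fix $\hbar>0$ and put $\sigma=2\pi/\hbar$, $q=e^{\ii\hbar}$ and $\tq=e^{2\pi\ii\sigma}$. Powers of $q$ and $\tq$ are defined through these exponents. \emph{We assume throughout that $\sigma$ is Diophantine}, i.e.\ $\operatorname{dist}(k\sigma,\Z)\geq ck^{-\gamma}$ for some $c,\gamma>0$ and all $k\geq1$. This excludes a set of measure zero. For $u=(u_1,u_2)\in\C^2$ let $E(u)=\exp(u_1x-\ii\hbar u_2\partial_x)$, so that
\[
E(u)\psi(x)=e^{u_1(x-\ii\hbar u_2/2)}\psi(x-\ii\hbar u_2),\qquad E(u)E(u')=q^{u\wedge u'/2}E(u+u').
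\]
The \emph{quantum mirror curve} is the equation
\begin{equation}\label{eq:P}
P\psi=0,\qquad P=\sum_{w\in\cA}a_wE(w),\qquad a_w\in\C^\times.
\end{equation}
We choose coordinates on $\Z^2$ in which no edge of $\cT$ is horizontal. Then \eqref{eq:P} is a difference equation with step $\ii\hbar$, its order $r$ is the height of $\Delta$, and its two extreme coefficients are monomials in $e^x$.

Call $a=(a_w)$ \emph{$L$-large} if the following holds for each triangle $v$ of $\cT$: at the point $\xi\in\R^2$ where the three functions $\log|a_w|+w\cdot\xi$, $w\in v$, agree, they exceed all the other such functions by at least $L$. These conditions define the neighborhoods of the large radius limit of $X$.

\begin{defn}
The \emph{quantum mirror map} is $a\mapsto\hat a$, where
\begin{equation}\label{eq:mirror}
\hat a_w=a_w\exp\CT\log\big(P\cdot(a_wE(w))^{-1}\big).
\end{equation}
The logarithm is expanded around $1$, and $\CT$ is the coefficient of $E(0)$. We denote by $\mu\in\C^{\cA}$ any choice of logarithms of the $\hat a_w$.
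\end{defn}

For $q=1$ this is the mirror map whose inverse is the SYZ map of \cite{CLT,CCLT}. Its quantization goes back to \cite{ACDKV}; see \cite{GRZZ} for an enumerative interpretation.

Let $\Gamma$ be the corner locus of $\max_w(\re\mu_w+w\cdot\xi)$. Its vertices are the triangles $v$ of $\cT$, its complementary regions are indexed by $\cA$, and we call its unbounded edges \emph{legs}. A \emph{half-edge} $h$ at $v$ is dual to a side of $v$, running counterclockwise from $w_h$ to $w'_h$. Let $h^+$ and $h^-$ be the next and the previous half-edge at $v$, and let $\bar h$ be the opposite half-edge if $h$ lies on a compact edge. Put
\[
\epsilon_h=w'_h-w_h,\qquad r_h=(\epsilon_h)_2\neq0,\qquad \lambda_h=\mu_{w_h}-\mu_{w'_h}+\tfrac{\ii\hbar}{2}\,w_h\wedge w'_h .
\]
Then $h$ points to the right exactly when $r_h>0$. The complexified abscissa of $v$ is $x_v=\sum_{h\in v}r_h\,\mu_{w_{h^-}}$, and we also need
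\begin{equation}\label{eq:xh}
x_h=\lambda_hr_{h^+}-\lambda_{h^+}r_h=x_v-\tfrac{\ii\hbar}{2}(w'_h)_2 .
\end{equation}
A compact edge $e$ which leads from $v$ along $h$ to $v'$ has K\"ahler parameter $t_e=(x_{v'}-x_v)/r_h$. For a leg $\ell$ we put $t_\ell=-x_\ell/r_\ell$.

The operator $\epsilon_1x-\ii\hbar\epsilon_2\partial_x$ has eigenvalue $\Lambda$ on the Gaussian
\[
g_{\epsilon,\Lambda}(x)=|\epsilon_2|^{-1/2}\exp\Big(\frac{\ii}{\hbar\epsilon_2}\big(\Lambda x-\tfrac12\epsilon_1x^2\big)\Big).
\]
For $m\in\Z$ write $g_{h,m}=g_{\epsilon_h,\lambda_h+2\pi\ii(m+1/2)}$. We will see that on every leg $\ell$ equation \eqref{eq:P} has unique \emph{WKB solutions}
\begin{equation}\label{eq:WKB}
\psi_{\ell,m}(x)=\psi_{\ell,m}(x;\mu)=g_{\ell,m}(x)\Big(1+\sum_{j\geq1}c_je^{-jx/r_\ell}\Big),
\end{equation}
which converge for $\re x/r_\ell\gg0$. We call $(\ell,m)$ \emph{outgoing} if $m\geq0$ and \emph{incoming} if $m<0$. A function has the \emph{expansion} $\sum c_{\ell,m}\psi_{\ell,m}$ if, for either sign, it equals the sum of the terms with $\pm r_\ell>0$ on a half-plane $\pm\re x\gg0$.

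We turn to the enumerative side. Let $W_{\nu^1\nu^2\nu^3}$ be the topological vertex \cite{AKMV}, and let $\kappa(\nu)=\sum_i\nu_i(\nu_i-2i+1)$. Given partitions $\nu=(\nu_\ell)$ on the legs, define
\begin{equation}\label{eq:Z}
Z_\nu(\mu)=\sum\ \prod_{e}e^{-\sigma t_e|\nu_e|}\prod_vW_{\nu_h\nu_{h^+}\nu_{h^-}}(\tq)\prod_h\tq^{\,\kappa(\nu_h)r_{h^+}/2r_h}.
\end{equation}
The sum is over all ways to put partitions $\nu_h$ on the remaining half-edges with $\nu_{\bar h}=\nu_h^t$, and the first product includes the legs. By \cite{LLLZ,MOOP}, the $Z_\nu$ are the Schur coefficients of the disconnected generating function of open Gromov-Witten invariants of $X$ in all genera, with an Aganagic-Vafa brane on each leg. The string coupling is $4\pi^2/\hbar$, the framings are $r_{\ell^+}/r_\ell$, and the Novikov variables are the $e^{-\sigma t_e}$ up to signs (a B-field).

For an interior point $w$ of $\Delta$, let $\chi_w$ be the number of triangles containing $w$, and let $\Pi_w(a)$ be the instanton part of the quantum B-period. It is the holonomy of the WKB solutions around the region $w$, defined in \eqref{eq:Pi}. Put
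\begin{align}
J(\mu)&=\frac1{12\pi\hbar}\sum_v\frac{x_v^3}{r_hr_{h^+}r_{h^-}}+\sum_{w\text{ interior}}\Big(\frac{\pi(6-\chi_w)}{6\hbar}-\frac{\hbar\chi_w}{48\pi}+\frac{\Pi_w}{2\pi}\Big)\mu_w,\label{eq:J}\\
\tau_\nu(\mu)&=\sum_{n}e^{J(\mu+2\pi\ii n)-J(\mu)}\,Z_\nu(\mu+2\pi\ii n),\label{eq:tau}
\end{align}
where $n\in\Z^\cA$ runs over the vectors supported on interior points. Our main result is the following.

\begin{thm}\label{thm:main}
There is a constant $L_0=L_0(\cT,\hbar)$ such that the following holds for every $L_0$-large $a$ and every choice of $\mu$.
\begin{enumerate}
\item The series $\tau_\nu(\mu)$ converge absolutely, as sums over $n$ and partitions.
\item Every entire solution of \eqref{eq:P} has a unique expansion. A nonzero entire solution without incoming terms exists if and only if $\tau_\emptyset(\mu)=0$.
\item Let $\tau_\emptyset(\mu)\neq0$. For each incoming $\alpha$ there is a unique entire solution with an expansion $\psi_\alpha+\sum_{\beta\text{ outgoing}}\mathbb S_{\beta\alpha}\psi_\beta$. If $\nu_\ell=(m^\ell_1,m^\ell_2,\ldots|\,n^\ell_1,n^\ell_2,\ldots)$ in Frobenius notation, then
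\begin{equation}\label{eq:main}
\det\Big(\mathbb S_{(\ell,\,m^\ell_i),\,(\ell',\,-n^{\ell'}_j-1)}\Big)_{(\ell,i),(\ell',j)}=(-1)^{\sum n^\ell_j}\,\frac{\tau_\nu(\mu)}{\tau_\emptyset(\mu)}.
\end{equation}
\end{enumerate}
\end{thm}

So all the open partition functions, with arbitrarily many boundary components, are encoded in the scattering matrix $\mathbb S$ of one difference equation.

Sums of the shape \eqref{eq:tau} come from the topological string/spectral theory correspondence of Grassi, Hatsuda and Mari\~no \cite{GHM,CGM}. For example, for $K_{\bP^2}$ with the three boundary coefficients equal to $1$, formula \eqref{eq:J} reads $J=\frac{3}{4\pi\hbar}\mu_0^3+(\frac{\pi}{2\hbar}-\frac{\hbar}{16\pi})\mu_0+\frac{\Pi_0}{2\pi}\mu_0$, and its polynomial part is the one found in \cite{GHM}. The open version of this correspondence is the following prediction, which was sharpened by Fran\c cois and Grassi \cite{FG}.

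\begin{conj}[Mari\~no-Zakany \cite{MZ1,MZ2}]\label{conj}
Multiply the WKB solution by the one-brane open partition function at coupling $4\pi^2/\hbar$, and sum over the sheets of the mirror curve and over the shifts $\mu\mapsto\mu+2\pi\ii n$. The result is an entire solution of \eqref{eq:P}, and it is an eigenfunction when the corresponding closed sum vanishes.
\end{conj}

These papers test the conjecture on examples, chiefly $K_{\bP^1\times\bP^1}$. We know of no published proof for any $X$ with a compact divisor. We prove the following precise form of it for every $X$. List the boundary points of $\cA$ counterclockwise as $w_0,w_1,\ldots$, and let leg $\ell$ be dual to $[w_\ell,w_{\ell+1}]$. Let $\mu^{(\ell)}$ be obtained from $\mu$ by adding $2\pi\ii$ to $\mu_{w_1},\ldots,\mu_{w_\ell}$. Write $\tau_{\ell,k}$ for $\tau_\nu$ when $\nu_\ell$ is a single row of length $k$ and the other partitions are empty.

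\begin{thm}\label{thm:wave}
For every $L_0$-large $a$ there is an entire solution $\Psi$ of \eqref{eq:P} with
\[
\Psi(x)=\sum_{\ell:\ \pm r_\ell>0}b_\ell\sum_{k\geq0}\tau_{\ell,k}(\mu^{(\ell)})\,\psi_{\ell,k-1}(x;\mu^{(\ell)})\qquad\text{for }\pm\re x\gg0 .
\]
Here $b_0=1$ and $b_\ell=b_{\ell-1}k_{w_\ell}(\mu^{(\ell-1)})$, where the nonzero constants $k_w$ are given by \eqref{eq:kw}. The incoming part of $\Psi$ is $\tau_\emptyset(\mu)\psi_{0,-1}(x;\mu)$.
\end{thm}

\begin{cor}\label{cor:L2}
Suppose in addition that $\mu_w$ is real for all boundary points $w$, and that $\tau_\emptyset(\mu)=0$. Then $E(w/2)\psi\in L^2(\R)$ for all $w\in\cA$, both for $\psi=\Psi$ and for the nonzero solution $\psi$ of Theorem~\ref{thm:main}(2).
\end{cor}

If $X$ is the canonical bundle of a toric del Pezzo surface, with the interior point at the origin, then $P=H+a_0$, and these functions are square integrable solutions of the eigenvalue equation $H\psi=-a_0\psi$.

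The proof goes as follows. Near each vertex of $\Gamma$, a Newton iteration reduces $P$ to a three-term operator, and the coefficients of this operator turn out to be the $\hat a_w$. This is how the mirror map enters. The three-term equation is solved by a Barnes integral of the quantum dilogarithm. The key observation is that its scattering matrix is exactly the matrix by which Aganagic, Dijkgraaf, Klemm, Mari\~no and Vafa \cite{ADKMV} express the topological vertex through free fermions, evaluated at the dual parameter $\tq$. Matching the local solutions along the edges is a linear problem, and expanding its Fredholm minors gives \eqref{eq:tau}.

We rely on the proof of the fermionic vertex formula by Wang, Yang and Zhou \cite{WYZ}. Several of the ideas have precedents. Three-term operators were treated with the quantum dilogarithm by Kashaev and Mari\~no \cite{KM}, and modular duality was applied to $K_{\bP^1\times\bP^1}$ by Kashaev and Sergeev \cite{KS}. That gluing fermionic vertices around loops produces a sum over charges is known from \cite{ADKMV,DZ}. Fredholm determinants attached to pants decompositions appear, for differential equations, in the work of Gavrylenko and Lisovyy \cite{GL}. For the local theory of $q$-difference equations with $|q|=1$ see \cite{DV}, and for quantization conditions in a four-dimensional limit of the problem see \cite{BGR}.

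Section~\ref{sec:normal} constructs the normal forms and the WKB solutions. Section~\ref{sec:vertex} solves the three-term equation, and Section~\ref{sec:gluing} glues its solutions. The theorems are proved in Section~\ref{sec:det}. In Section~\ref{sec:disc} we say which parts of the correspondence are left untouched.

\section{Normal forms and the quantum mirror map}\label{sec:normal}

In this section we reduce $P$ to three terms near each vertex of $\Gamma$, and to two terms along each edge. The main result is Proposition~\ref{prop:normal}. The letter $C$ stands for constants which do not depend on $a$ or $\mu$, whereas ``$\mathrm{const}$'' may depend on both.

\subsection{Preliminaries}
Put $[j]_q=q^{j/2}-q^{-j/2}$ and $[N]_q!=[1]_q\cdots[N]_q$.

\begin{lem}\label{lem:small}
There is $\delta>0$ such that $\big|\log|[N]_q!|\big|\leq CN^{1-\delta}$, and likewise for $\tq$.
\end{lem}
\begin{proof}
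Both $\sigma$ and $1/\sigma$ are Diophantine; let $\alpha$ be either of them. Truncating $\log|2\sin\pi t|$ from below at $-C\log N$ does not change its values at $t=\alpha,\ldots,N\alpha$. The truncated function has variation $O(\log N)$ and mean $O(1/N)$. The discrepancy of these points is $O(N^{-2\delta})$ for some $\delta>0$, so Koksma's inequality applies \cite[Chapter 2, Theorems 3.2 and 5.1]{KN}.
\end{proof}

Hence the $q$-exponential $\Theta_q(Y)=\exp\sum_{j\geq1}Y^j/(j[j]_q)$ and its reciprocal are holomorphic for $|Y|<1$. They satisfy
\begin{gather}
\Theta_q(Y)=\sum_{j\geq0}\frac{q^{j(j-1)/4}}{[j]_q!}Y^j,\qquad \Theta_q(Y)^{-1}=\sum_{j\geq0}\frac{(-1)^jq^{-j(j-1)/4}}{[j]_q!}Y^j,\label{eq:Theta}\\
\Theta_q(q^{-1}Y)=(1-q^{-1/2}Y)\,\Theta_q(Y).\label{eq:Theta2}
\end{gather}

For $S\subset\R^2$ let $\cB(S)$ be the Banach algebra of series $\sum_{u\in\Z^2}c_uE(u)$ with finite norm $\sum|c_u|\sup_{\xi\in S}e^{u\cdot\xi}$. The functional $\CT$ is a continuous trace on it. Differentiating along a path therefore gives
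\begin{equation}\label{eq:CT}
\CT\log(AB)=\CT\log A+\CT\log B
\end{equation}
whenever $A$ and $B$ are within $1/4$ of $1$.

We say that a holomorphic function $\psi$ on a vertical strip is \emph{carried by $S$} if, for each real $x_0$ in the strip, there is a compact interval $I$ with $\{x_0\}\times I\subset S$ and
\[
|\psi(x_0-\ii s)|\leq\mathrm{const}\cdot\max_{y\in I}e^{ys/\hbar},\qquad s\in\R,
\]
locally uniformly in $x_0$. For real $u$, applying $E(u)$ multiplies the best constant by at most $\max_{y\in I}e^{u\cdot(x_0,y)}$. So $\cB(S)$ acts on such functions by absolutely convergent series. The Gaussian $g_{\epsilon,\Lambda}$ is carried by the line $\epsilon\cdot\xi=\re\Lambda$. In particular, $g_{h,m}$ is carried by the line containing $h$.

\subsection{The normal form at a vertex}
We identify a half-edge with the whole leg, or with the half of the compact edge, that it represents. Let $S_v$ be the $\rho_0$-neighborhood of the union of the three half-edges at $v$. The large constant $\rho_0$ will be fixed in Section~\ref{sec:gluing}.

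\begin{prop}\label{prop:normal}
Let $a$ be $L$-large with $L$ sufficiently large. Then \eqref{eq:mirror} converges, and there are $R_v,R'_v\in\cB(S_v)$ of the form $1+O(e^{-L/2})$ such that
\[
R'_vPR_v=P_v:=\sum_{w\in v}\hat a_wE(w).
\]
\end{prop}

\begin{proof}
In this proof we use the tropical curve of the $\log|a_w|$. It will turn out to be within $O(e^{-L/2})$ of $\Gamma$. Let $w_0,w_1,w_2$ be the corners of $v$ in counterclockwise order. Let $l_c\in(0,\infty]$ be the lattice length of the half-edge dual to the side opposite $w_c$. For $n\in\Z^3$ put $M_n=\prod_ca_{w_c}^{n_c}\cdot E(\sum_cn_cw_c)$, and call $\sum n_c$ its degree. Since $v$ is unimodular, the $M_n$ of any fixed degree are multiples of the $E(u)$, $u\in\Z^2$, each occurring once. On series of fixed degree define the submultiplicative norms
\[
\Big\|\sum c_nM_n\Big\|_\rho=\sum|c_n|\,e^{\rho|n|}\max_ce^{l_cn_c^-},
\]
where $|n|=\sum|n_c|$, $n_c^-=\max(-n_c,0)$ and $\infty\cdot0=0$. At lattice distance $s$ along the half-edge $c$, a monomial $M_n$ of degree zero has size $e^{-n_cs}$. So in degree zero, $\|\cdot\|_\rho$ dominates the norm of $\cB(S_v)$ once $\rho$ is large.

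Write $P=P^0+V$ in degree one, where $P^0=\sum_cM_{e_c}$. A term of $V$ is smaller than the dominant terms by a factor $e^{-L}$ at the vertex, and is nowhere larger than them on the adjacent edges. Its relative size is therefore at most $e^{-L/2}$ on the three half-edges, and $\|V\|_\rho=O(e^{-L/2})$.

We claim that every $V$ of degree one can be written as
\begin{equation}\label{eq:hom}
V=\alpha P^0+P^0\beta+\sum_c\delta_cM_{e_c},\qquad \|\alpha\|_{\rho-\eta},\ \|\beta\|_{\rho-\eta},\ |\delta_c|\leq e^{C\eta^{-C}}\|V\|_\rho,
\end{equation}
for $0<\eta\leq1$. Let $k$ have degree zero, and put $\phi_c=(\sum_i k_iw_i)\wedge w_c$, so that $\phi_{c+1}-\phi_{c+2}=k_c$. Then
\[
q^{-\phi_c/2}M_kP^0-q^{\phi_c/2}P^0M_k=[k_{c+1}]_qM_{k+e_{c+2}}-[k_{c+2}]_qM_{k+e_{c+1}}.
\]
If $n$ has degree one and is not a basis vector, choose $i,j$ with $n_i>0>n_j$ and take $k=n-e_i$. Modulo expressions $\alpha P^0+P^0\beta$ we obtain
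\[
M_n\equiv\frac{[n_i-1]_q}{[n_j]_q}\,M_{n-e_i+e_j}.
\]
After at most $|n|$ such steps we reach a basis vector. Neither $|n|$ nor any $n_c^-$ increases along the way, and the same holds for the auxiliary $k$. The accumulated coefficients are quotients of boundedly many $q$-factorials, so they are at most $e^{C|n|^{1-\delta}}$ by Lemma~\ref{lem:small}. This proves \eqref{eq:hom}.

Now
\[
(1-\alpha)(P^0+V)(1-\beta)=\sum_c(1+\delta_c)M_{e_c}+V',\qquad V'=\alpha(P^0+V)\beta-\alpha V-V\beta .
\]
Replace $a_{w_c}$ by $(1+\delta_c)a_{w_c}$ in the definition of the $M_n$, keeping the $l_c$. If $|\delta_c|\leq\eta/2$, this costs a further $\eta$ in $\rho$. Iterate, with $\eta=k^{-2}$ at the $k$-th step. The total loss in $\rho$ is bounded, and the norms $\varepsilon_k$ of the remainders satisfy $\varepsilon_{k+1}\leq e^{Ck^C}\varepsilon_k^2$. Hence $\varepsilon_k\leq(C\varepsilon_1)^{2^{k-1}}$. For large $L$ the products of the factors $1-\alpha$ and $1-\beta$ converge, and
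\[
R'_vPR_v=\sum_{w\in v}a'_wE(w),\qquad a'_w/a_w=1+O(e^{-L/2}).
\]

After multiplying by scalars we may assume that $\CT\log R_v=\CT\log R'_v=0$. Given $w\in v$, choose $\xi\in S_v$ at which the term $w$ is a hundred times larger than the other two terms of $P^0$. Multiply the last identity on the right by $(a_wE(w))^{-1}$ and apply \eqref{eq:CT} in $\cB(\{\xi\})$. Conjugation by $E(w)$ preserves $\CT\log$, and the two sides of $v$ at $w$ are linearly independent. So we get $\CT\log(P\cdot(a_wE(w))^{-1})=\log(a'_w/a_w)$, that is, $a'_w=\hat a_w$.
\end{proof}

The $R_v$ are chosen once for the given $a$, independently of $\mu$.

\subsection{WKB solutions}
Put $\eta_h=(\epsilon_h)_1x-\ii\hbar r_h\partial_x$. At each vertex we have $\sum\eta_h=0$, $[\eta_h,\eta_{h^+}]=\ii\hbar$ and $\sum\lambda_h=\ii\hbar/2$. A direct computation gives
\begin{equation}\label{eq:shift}
e^{t\eta_{h^+}}g_{\epsilon_h,\Lambda}=\exp\Big(\frac{r_{h^+}}{r_h}\big(t\Lambda+\tfrac{\ii\hbar}2t^2\big)\Big)g_{\epsilon_h,\Lambda+\ii\hbar t},\qquad g_{\epsilon_h,\Lambda+\ii\hbar t}=e^{-tx/r_h}g_{\epsilon_h,\Lambda}.
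\end{equation}
More generally, $E(u)g_{\epsilon,\Lambda}$ is a multiple of $g_{\epsilon,\Lambda+\ii\hbar\,\epsilon\wedge u}$.

With $X_h=e^{\eta_{h^+}-\lambda_{h^+}}$ and $Y_h=e^{\lambda_h-\eta_h}$ we have $X_hY_h=qY_hX_h$ and
\[
P_v=\hat a_{w'_h}E(w'_h)(1+X_h+Y_h).
\]
Let $P_h$ be the binomial obtained by dropping $X_h$. Then $P_{\bar h}=P_h$ and $P_hg_{h,m}=0$. Put $R_h=\Theta_q(-q^{1/2}X_h)$, which converges along $h$ away from the vertex. By \eqref{eq:Theta2},
\begin{equation}\label{eq:Rh}
(1+X_h+Y_h)R_h=(1+X_h)R_h(1+Y_h).
\end{equation}
So $R_vR_hg_{h,m}$ solves \eqref{eq:P} on the vertical strip over $h$.

\begin{lem}\label{lem:edge}
There are numbers $s_h=1+O(e^{-L/2})$, independent of $m$ and of the choice of $\mu$, such that the solutions $\psi_{h,m}=s_h^{-1}R_vR_hg_{h,m}$ have the following properties. On a leg they are the unique solutions of the form \eqref{eq:WKB}. On a compact edge, $\psi_{h,m}=\psi_{\bar h,-m-1}$ near the midpoint.
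\end{lem}
\begin{proof}
Write $g_{h,m}=g_{\epsilon_h,\Lambda}$. If $U=\sum c_uE(u)$, then $Ug_{h,m}$ is a series in the $g_{\epsilon_h,\Lambda+\ii\hbar j}$, and the coefficient with $j=0$ is $\sum_kc_{k\epsilon_h}e^{k\Lambda}$. It does not depend on $m$ or on the choice of $\mu$, because $e^\Lambda=-e^{\lambda_h}$.

On a leg, only terms with $j\geq0$ occur for $U=R_vR_h$, and we let $s_h$ be this coefficient. The terms of $P$ on the corresponding side of $\Delta$ act on $g_{\epsilon_h,\Lambda+\ii\hbar j}$ through a polynomial in $q^je^\Lambda$. For large $L$ its roots have distinct absolute values, so it vanishes only for $j=0$. Thus the $c_j$ in \eqref{eq:WKB} are determined recursively.

On a compact edge from $v$ to $v'$, work in the algebra of a small disk about the midpoint. By \eqref{eq:Rh}, $U=(R_{v'}R_{\bar h})^{-1}R_vR_h$ satisfies $P_hU=U'P_h$ for some $U'$. So $(1+Y_h)Ug_{h,m}=0$. Since $1+Y_h$ acts on $g_{\epsilon_h,\Lambda+\ii\hbar j}$ by $1-q^{-j}$, we find $Ug_{h,m}=s_hg_{h,m}$ for a number $s_h$. As $g_{h,m}=g_{\bar h,-m-1}$, we can take $s_{\bar h}=1$.
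\end{proof}

For $w\in\cA$ we define
\begin{equation}\label{eq:Pi}
\Pi_w=-\ii\sum_{h:\ w'_h=w}\log(s_{h^+}/s_h)=O(e^{-L/2}).
\end{equation}
This does not depend on the choices made; see Remark~\ref{rem:indep}.

\begin{lem}\label{lem:indep}
Consider a vertical strip whose real trace contains no abscissa of a vertex. On each edge of $\Gamma$ lying over it, choose a half-edge $h$ and $|r_h|$ consecutive values of $m$. The Casoratian $\Cas=\det(\psi_{h,m}(x-\ii\hbar k))_{0\leq k<r}$ of these $r$ solutions has no zeros. Every holomorphic solution on the strip is uniquely a convergent series $\sum_h\sum_{m\in\Z}c_{h,m}\psi_{h,m}$.
\end{lem}
\begin{proof}
Fix $x$. It suffices to show that the sequences $k\mapsto\psi_{h,m}(x-\ii\hbar k)$ are linearly independent. Such a sequence is a product of two factors. The first depends only on $h$ and has modulus $e^{ky_h}$, where $y_h$ is the height of the edge over $\re x$. The second is a nonzero absolutely convergent series $\sum_jc_je^{k(2\pi\ii m+\ii\hbar j)/r_h}$. The $y_h$ are distinct, and an almost periodic sequence which tends to zero vanishes. So a relation splits into relations on single edges. There the frequencies belonging to different pairs $(m\bmod r_h,\,j)$ are distinct, since $\sigma$ is irrational.

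A solution is therefore a combination of the chosen ones with holomorphic $\ii\hbar$-periodic coefficients. Expand these in powers of $e^{\sigma x}$ and use $\psi_{h,m+r_h}=e^{-\sigma x}\psi_{h,m}$.
\end{proof}

The lemma also applies to $P_v$ and its solutions $R_hg_{h,m}$.

\section{The three-term equation and the topological vertex}\label{sec:vertex}

In this section we fix a vertex $v$ and compute the scattering matrix of $P_v\psi=0$. The result is Proposition~\ref{prop:vertex}.

\subsection{A Barnes integral}
Put $Q=\pi+\hbar/2$ and $\zeta=(q\tq)^{1/24}$. Faddeev's quantum dilogarithm is
\[
\Phi(p)=\exp\int_{\R+\ii0}\frac{e^{-\ii kp}}{4\sinh(\pi k)\sinh(\hbar k/2)}\frac{dk}{k}.
\]
We use the following standard properties \cite{FKV}. The function $\Phi$ is meromorphic, tends to $1$ as $p\to-\infty$, and satisfies
\begin{gather*}
\Phi(p-\tfrac{\ii\hbar}2)=(1+e^p)\Phi(p+\tfrac{\ii\hbar}2),\qquad \Phi(p-\pi\ii)=(1+e^{\sigma p})\Phi(p+\pi\ii),\\
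\Phi(p)\Phi(-p)=\zeta e^{\ii p^2/2\hbar}.
\end{gather*}
Its poles are the simple poles $\ii(Q+\hbar j+2\pi k)$, $j,k\geq0$, with residues
\begin{equation}\label{eq:res}
-\sigma^{-1/2}e^{\pi\ii/4}\zeta^{-1}\big/(q;q)_j(\tq;\tq)_k .
\end{equation}
For $\re p<0$ we have
\begin{equation}\label{eq:Phi}
\Phi(p)=\Theta_q(-e^p)\,\Theta_{\tq}(-e^{\sigma p}),
\end{equation}
because the quotient of the two sides has the periods $\ii\hbar$ and $2\pi\ii$. When $\Phi$ is applied to an operator, we mean this double series.

\begin{prop}\label{prop:Barnes}
Let $\Lambda=(\Lambda_h)_{h\in v}$ satisfy $\sum\Lambda_h=\ii Q$, and let $\xi\in\R^2$ be the point with $\epsilon_h\cdot\xi=\re\Lambda_h$. For any sufficiently large constant $C_0$ there is a nonzero entire function $\Omega_\Lambda$ such that
\begin{equation}\label{eq:Omega}
\Omega_\Lambda=\sum_{h:\ \pm r_h>0}B_h\,\Phi(\eta_{h^+}-\Lambda_{h^+}+\ii Q)\,g_{\epsilon_h,\Lambda_h}\qquad\text{for }\pm(\re x-\xi_1)>C_0,
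\end{equation}
where
\begin{equation}\label{eq:ratio}
\frac{B_{h^+}}{B_h}=\frac{\iota_h}{\zeta}\exp\frac{\ii(\Lambda_hr_{h^+}-\Lambda_{h^+}r_h)^2}{2\hbar\,r_hr_{h^+}},\qquad
\iota_h=\begin{cases}-\ii&\text{if }r_hr_{h^+}>0,\\ 1&\text{if }r_hr_{h^+}<0.\end{cases}
\end{equation}
On the strip $|\re x-\xi_1|<C_0+1$, the function $\Omega_\Lambda$ is carried by a disk about $\xi$ whose radius $C_1$ does not depend on $\Lambda$.
\end{prop}

\begin{proof}
Formula \eqref{eq:ratio} prescribes the value of the quotient of two leading terms at its critical point. Hence the assertion is preserved by the operators $E(u)$, $u\in\C^2$, which act transitively on the $\Lambda$. It is also preserved by multiplication with $e^{\ii\alpha x^2}$, $\alpha\in\R$, and by real rescalings of $x$, which act on the $\epsilon_h$ through $SL_2(\R)$. So we may label the half-edges $0,1,2$ and assume that
\[
\epsilon_0=(0,1),\quad\epsilon_1=(-1,-f),\quad\epsilon_2=(1,f-1),\quad 0<f<1,\qquad\Lambda=(\ii Q,0,0).
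\]
Define
\[
\Omega(x)=\frac{e^{\pi\ii/4}}{\sqrt{2\pi\hbar}}\int e^{\ii px/\hbar}\,e^{\ii(f-1)p^2/2\hbar}\,\Phi(p)\,dp .
\]
The contour runs from $e^{3\pi\ii/4}\infty$ to $-1$, along the real axis to $1$, and on to $e^{\pi\ii/4}\infty$. By \eqref{eq:Phi} and the inversion formula, $\Phi(p)$ is bounded for $\re p\leq-1$, and $e^{-\ii p^2/2\hbar}\Phi(p)$ is bounded for $\re p\geq1$. So the integrand has Gaussian decay at both ends, and $\Omega$ is entire. For bounded $\re x$ we may turn the two ends into vertical rays $\re p=\pm R$, with $R$ large. This gives $|\Omega(x)|\leq Ce^{R|\im x|/\hbar}$, which is the last assertion.

Let $\re x\gg0$. We claim that $|\Phi|\leq e^{CN}$ on some horizontal segment from $-1+\ii T$ to $1+\ii T$ with $T\in[N\hbar,N\hbar+1]$. Indeed, the functional equation reduces this to a lower bound for a product of $N$ factors $|1+e^{s+\ii\theta}|\geq C^{-1}|1+e^{\ii\theta}|$, and the mean over $T$ of each $\log|1+e^{\ii\theta}|$ is bounded below. We may therefore close the contour upwards. By \eqref{eq:res}, the pole $p=\ii(Q+\hbar t)$, $t=j+\sigma k$, contributes
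\[
B_0\,\frac{e^{\ii(1-f)(Qt+\hbar t^2/2)}}{(q;q)_j(\tq;\tq)_k}\,g_{\epsilon_0,\ii Q+\ii\hbar t},\qquad B_0=\zeta^{-1}e^{\ii(1-f)Q^2/2\hbar}.
\]
The coefficient of $e^{tp}$ in \eqref{eq:Phi} is $e^{\ii\hbar t^2/2}/(q;q)_j(\tq;\tq)_k$. So by \eqref{eq:shift} these contributions add up to $B_0\Phi(\eta_1+\ii Q)g_{\epsilon_0,\ii Q}$.

Let $\re x\ll0$. In the half-strip $|\re p|\leq1$, $\im p\leq0$, the functional equation gives $|\Phi(p)|\leq Ce^{C|p|}$. So we may push the segment $[-1,1]$ down to $-\ii\infty$. The contour splits into one piece in $\re p\leq-1$ and one in $\re p\geq1$. Insert \eqref{eq:Phi} on the first and the inversion formula on the second, and integrate term by term. The resulting Fresnel integrals give
\[
\Omega=\Phi(\eta_0)\,g_{\epsilon_2,0}+\ii\zeta\,\Phi(-\eta_0)^{-1}g_{\epsilon_1,0}.
\]
For $t=j+\sigma k$ we have
\[
e^{t(\eta_2+\ii Q)}g_{\epsilon_1,0}=(-1)^{j+k}q^{-j(j-1)/2}\tq^{-k(k-1)/2}e^{-t\eta_0}g_{\epsilon_1,0},
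\]
so \eqref{eq:Theta} shows that $\Phi(-\eta_0)^{-1}g_{\epsilon_1,0}=\Phi(\eta_2+\ii Q)g_{\epsilon_1,0}$. Thus \eqref{eq:Omega} holds with $B_1=\ii\zeta$ and $B_2=1$. Finally \eqref{eq:ratio} follows from $e^{\ii Q^2/2\hbar}=\ii\zeta^3$.
\end{proof}

For $\mathbf m=(m_h)\in\Z^3$ with $\sum m_h=-1$, let $\Omega_{\mathbf m}$ be the function $\Omega_\Lambda$ with $\Lambda_h=\lambda_h+2\pi\ii(m_h+\frac12)$. Let $\cV_v$ be the span of these functions. This space does not depend on the choice of $\mu$. Put $U_h=e^{\sigma(\eta_h-\lambda_h)}$; these operators commute with all $E(u)$, $u\in\Z^2$. By \eqref{eq:Phi}, the term $h$ in the expansion of $\Omega_{\mathbf m}$ is
\begin{equation}\label{eq:Omegam}
B_h\,R_h\,\Theta_{\tq}(\tq^{-m_{h^+}}U_{h^+})\,g_{h,m_h}.
\end{equation}
Since $U_{h^+}g_{h,m}$ is a multiple of $g_{h,m+1}$, this is a series in the solutions $R_hg_{h,m}$. Hence $P_v\cV_v=0$.

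\subsection{The scattering matrix of a vertex}
Write $[j]=[j]_{\tq}$ and $\kappa_{mn}=m(m+1)-n(n+1)$. For $m,n\geq0$ the matrix of \cite{ADKMV} has the entries
\begin{align*}
A^{hh}_{mn}&=\frac{(-1)^n\,\tq^{\kappa_{mn}/4}}{[m+n+1]\,[m]!\,[n]!},\\
A^{hh^\pm}_{mn}&=\pm(-1)^n\,\tq^{\kappa_{mn}/4\pm1/6}\sum_{l=0}^{\min(m,n)}\frac{\tq^{\pm(l+1)(m+n-l)/2}}{[m-l]!\,[n-l]!}.
\end{align*}
The following is the main theorem of \cite{WYZ}, written as a determinant by Wick's theorem.

\begin{thm}[Wang-Yang-Zhou]\label{thm:WYZ}
If $\nu_h=(m^h_1,m^h_2,\ldots|\,n^h_1,n^h_2,\ldots)$ for $h\in v$, then
\[
W_{\nu_h\nu_{h^+}\nu_{h^-}}(\tq)=(-1)^{\sum n^{h'}_j}\det\Big(A^{hh'}_{m^h_i\,n^{h'}_j}\Big)_{(h,i),(h',j)}.
\]
\end{thm}

Choose nonzero constants $D_h$ and put $d_{h,m}=D_hU_{h^+}^mg_{h,0}$ for $m\in\Z$. By \eqref{eq:shift} and \eqref{eq:xh},
\begin{equation}\label{eq:d}
d_{h,m}=D_{h,m}\,g_{h,m},\qquad D_{h,m}=D_h\,\tq^{\,m(m+1)r_{h^+}/2r_h}\,e^{\sigma mx_h/r_h}.
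\end{equation}
As before, a term $R_hd_{h,m}$ is called incoming if $m<0$.

\begin{prop}\label{prop:vertex}
For suitable $D_h$, the space $\cV_v$ has a basis $\Omega_{h,n}$, with $h\in v$ and $n\geq0$, such that $\Omega_{h,n}$ has the expansion
\[
R_hd_{h,-n-1}+\sum_{h'\in v}\sum_{m\geq0}A^{h'h}_{mn}\,R_{h'}d_{h',m}.
\]
On the strip $|\re(x-x_v)|<C_0+1$, the function $\Omega_{h,n}$ is carried by the disk of radius $C_1$ about $v$, with constant at most $\mathrm{const}\cdot e^{Cn}$.
\end{prop}

\begin{proof}
We omit the factors $R_h$ and write $\Theta=\Theta_{\tq}=\sum\vartheta_jY^j$ and $\Theta^{-1}=\sum\bar\vartheta_jY^j$. We have $U_hd_{h,m}=\tq^{m+1/2}d_{h,m}$ and $U_{h^-}U_{h^+}U_h=-\tq^{-1/2}$. It follows that
\begin{equation}\label{eq:lower}
U_{h^-}^{-m}d_{h,0}=(-1)^m\tq^{m(m+1)/2}d_{h,m},\qquad m\in\Z .
\end{equation}
Let $\Omega_{h,0}$ be the multiple of $\Omega_{-e_h}$ with incoming term $d_{h,-1}$. By \eqref{eq:Omegam}, \eqref{eq:lower} and \eqref{eq:Theta}, its three terms are
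\begin{align*}
\Theta(U_{h^+})\,d_{h,-1}&=\Theta(U_{h^-}^{-1})^{-1}d_{h,-1}&&\text{on }h,\\
\gamma'_h\,\Theta(U_{h^-})\,d_{h^+,0}&&&\text{on }h^+,\\
\gamma_h\,\Theta(\tq U_h)\,d_{h^-,0}&=\gamma_h\,\Theta(U_{h^+}^{-1})^{-1}d_{h^-,0}&&\text{on }h^-,
\end{align*}
with nonzero constants $\gamma_h,\gamma'_h$. The operators $U_h$ permute the $\Omega_{\mathbf m}$ up to scalars. In particular $U_{h^+}\Omega_{h,0}=-\gamma_h\Omega_{h^-,0}$. Comparing the leading terms on $h$ and $h^+$ gives $1=-\gamma_h\gamma'_{h^-}$ and $\tq^{1/2}\gamma'_h=-\gamma_h\gamma_{h^-}$. Hence $\gamma_h\gamma_{h^+}\gamma_{h^-}=\tq^{1/2}$, and we can choose the $D_h$ so that $\gamma_h=\tq^{1/6}$ and $\gamma'_h=-\tq^{-1/6}$ for all $h$.

Next let $\sum m'_h=-2$. By \eqref{eq:Theta2} and \eqref{eq:Omegam}, the three functions $\Omega_{\mathbf m'+e_h}$ satisfy a linear relation with nonzero coefficients on the half-plane which lies under only one half-edge. The relation then holds everywhere. It allows us to move one unit from a positive entry of $\mathbf m$ to each of the other two entries. By induction on $\sum|m_h|$ we reduce to vectors with a single negative entry $m_h$, and then to those with $m_{h^+}=0$. So $\cV_v$ is spanned by the functions $U_{h^+}^{-l}\Omega_{h,0}$, $l\geq0$. Their incoming parts form a triangular system. Thus $\cV_v$ has a basis $\Omega_{h,n}$ with incoming parts $d_{h,-n-1}$, and an element of $\cV_v$ is determined by its incoming part.

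The two expressions for the term of $\Omega_{h,0}$ on $h$ now give
\[
\Omega_{h,n}=\sum_{l=0}^n\bar\vartheta_{n-l}\,U_{h^+}^{-l}\,\Omega_{h,0}=(-1)^n\tq^{-n(n+1)/2}\sum_{l=0}^n\vartheta_{n-l}\,U_{h^-}^{l}\,\Omega_{h,0},
\]
since both sums have incoming part $d_{h,-n-1}$. The bound on the strip follows from the first sum. Use the first sum on $h$ and $h^-$, and the second on $h^+$. For $m\geq0$ the coefficients of $d_{h,m}$, $d_{h^-,m}$ and $d_{h^+,m}$ are, respectively,
\begin{gather*}
\sum_{l=0}^n\bar\vartheta_l\,\vartheta_{m+n+1-l},\qquad (-1)^m\tq^{m(m+1)/2+1/6}\sum_l\bar\vartheta_{m-l}\bar\vartheta_{n-l},\\
-(-1)^n\tq^{-n(n+1)/2-1/6}\sum_l\vartheta_{m-l}\vartheta_{n-l}.
\end{gather*}
The first is $(-1)^n$ times the hook Schur function $s_{(m|n)}$ at the power sums $1/[j]$, and it equals $A^{hh}_{mn}$ by the hook formula. The other two equal $A^{h^-h}_{mn}$ and $A^{h^+h}_{mn}$, by \eqref{eq:Theta} and the identity
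\[
\tfrac{(m-l)(m-l-1)+(n-l)(n-l-1)}4=\tfrac{m(m+1)+n(n+1)}4-\tfrac{(l+1)(m+n-l)}2.\qedhere
\]
\end{proof}

\section{Gluing the local solutions}\label{sec:gluing}

In this section we reduce the connection problem for \eqref{eq:P} to a linear system. By Lemma~\ref{lem:small} we have $|A^{hh'}_{mn}|\leq e^{C_2(m+n+1)}$ for some $C_2$. We take $C_0$ so large that $\sigma C_0/|r_h|>C_2+1$ for all $h$. Then we take $\rho_0>C_1$ large, and finally $L_0$ large. None of these constants depends on $\im\mu$.

\subsection{Existence}
A \emph{mode} is a pair $(h,m)$, where $(h,m)$ is identified with $(\bar h,-m-1)$. It is outgoing at the vertex of $h$ if $m\geq0$, and incoming there if $m<0$. A mode on a compact edge is called \emph{internal}; it is outgoing at one end of the edge and incoming at the other. If $\beta=(h,m)$ is outgoing and $\alpha=(h',-n-1)$ is incoming at the same vertex, put
\begin{equation}\label{eq:K}
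K_{\beta\alpha}=\frac{s_hD_{h,m}}{s_{h'}D_{h',-n-1}}\,A^{hh'}_{mn}.
\end{equation}
All other entries of $K$ are zero. For every mode $\beta$ which is outgoing at some vertex, consider the equation
\begin{equation}\label{eq:system}
F_\beta:=c_\beta-\sum_\alpha K_{\beta\alpha}c_\alpha=0 .
\end{equation}

Let $x_e$ be the abscissa of the midpoint of a compact edge $e$. Then $\re t_e\geq L_0-1$, and \eqref{eq:d} gives
\begin{equation}\label{eq:mid}
|d_{h,m}(x_e)|=\mathrm{const}\cdot e^{-\sigma m\re t_e/2},\qquad m\in\Z .
\end{equation}
We measure internal coefficients by the rescaled variables $c_\beta g_\beta(x_e)$. In these variables the entries of the internal block $K_{\bullet\bullet}$ decay geometrically in $m$ and $n$. In particular they are absolutely summable, and so are the internal entries of any other row or column. Thus
\[
\cD(\mu)=\det(1-K_{\bullet\bullet})
\]
is defined, and it vanishes if and only if $1-K_{\bullet\bullet}$ has a nonzero bounded null vector.

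\begin{prop}\label{prop:glue}
Let $(c_\beta)$ solve \eqref{eq:system}. Assume that its rescaled internal part is bounded, and that only finitely many incoming coefficients on legs are nonzero. Then \eqref{eq:P} has an entire solution with expansion $\sum c_{\ell,m}\psi_{\ell,m}$. This solution is nonzero if $(c_\beta)\neq0$.
\end{prop}
\begin{proof}
For a vertex $v$ and for an edge $e$ with half-edge $h$, put
\[
\Psi_v=R_v\sum_{h'\in v}\sum_{n\geq0}\frac{c_{h',-n-1}}{s_{h'}D_{h',-n-1}}\,\Omega_{h',n},\qquad \Psi_e=\sum_{m\in\Z}c_{h,m}\psi_{h,m}.
\]
By \eqref{eq:mid}, the coefficients in the first sum are at most $\mathrm{const}\cdot e^{-\sigma n(L_0-1)/2}$. By Proposition~\ref{prop:vertex}, the sum converges on the strip $|\re(x-x_v)|<C_0+1$ to a function carried by $S_v$. So $\Psi_v$ is holomorphic there, and $P\Psi_v=0$ by Proposition~\ref{prop:normal}.

The same bound and \eqref{eq:system} give $|c_{h,m}/D_{h,m}|\leq\mathrm{const}\cdot e^{C_2m}$ for $m\geq0$. Apply this at each end of $e$. We see that $\Psi_e$ converges on the strip over $e$, except within distance $C_0$ of the abscissae of its ends. Proposition~\ref{prop:vertex}, Lemma~\ref{lem:edge} and \eqref{eq:system} say that
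\begin{equation}\label{eq:match}
\Psi_v=\sum_{e\ni v}\Psi_e\qquad\text{for }C_0<\pm\re(x-x_v)<C_0+1,
\end{equation}
where the sum is over the edges which leave $v$ on the given side.

For $x\in\C$, add the functions $\Psi_v$ for all $v$ with $|\re(x-x_v)|<C_0+\frac12$, and the functions $\Psi_e$ for all edges over $\re x$ which meet none of these vertices. Since the edges are long, no edge joins two such vertices. So \eqref{eq:match} shows that the sum is an entire solution, and it has the required expansion. For $L_0$ large, every edge passes over some real point at distance more than $C_0+1$ from the abscissae of all vertices. The last claim therefore follows from Lemma~\ref{lem:indep}.
\end{proof}

\begin{nb}\label{rem:indep}
Suppose that $R_v$ is replaced by another choice $R_vU$. The proof of Lemma~\ref{lem:edge} shows that $U$ acts on the solutions $R_hg_{h,m}$ by a scalar $u_h$. Applying $U$ to \eqref{eq:Omega} and using analytic continuation and Lemma~\ref{lem:indep}, we find that the three $u_h$ are equal. Hence the numbers \eqref{eq:Pi} depend only on $a$.
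\end{nb}

\subsection{Uniqueness}

\begin{prop}\label{prop:unique}
If $\cD(\mu)\neq0$, then an entire solution without incoming terms is zero.
\end{prop}
\begin{proof}
Let $\mathbf w_+$ consist of the $\psi_{\ell,m}$ with $r_\ell>0$ and $-r_\ell\leq m<0$. Let $\mathbf w_-$ consist of those with $r_\ell<0$ and $0\leq m<|r_\ell|$. We first show that their Casoratians are proportional.

All Casoratians of solutions satisfy one and the same equation $\Cas(x-\ii\hbar)=c\,e^{c'x}\Cas(x)$. Moreover, $\Cas(\mathbf w_\pm)$ has no zeros, and it is the product of the Gaussians $g_{\ell,m}$ involved with a function of period $2\pi\ii N$, for some integer $N>0$. So the second derivative of its logarithm has the periods $\ii\hbar$ and $2\pi\ii N$, and is constant. The periodic factor is then a multiple of $e^{\delta x}$ with $\delta\in\Q$. The quotient $\Cas(\mathbf w_+)/\Cas(\mathbf w_-)$ has period $\ii\hbar$, so it is a multiple of $e^{\gamma x}$ with $\gamma\in\sigma\Z$. Modulo $\Q$,
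\[
\gamma\equiv\frac\ii\hbar\Big(\sum_{r_\ell>0}(\lambda_\ell-\pi\ii r_\ell)+\sum_{r_\ell<0}(\lambda_\ell+\pi\ii|r_\ell|)\Big)=\frac\ii\hbar\sum_\ell\lambda_\ell=-\operatorname{Area}(\Delta)\equiv0 .
\]
As $\sigma$ is irrational, $\gamma=0$.

Now take $r$ entire solutions whose incoming terms all belong to $\mathbf w_+$. Their Casoratian, divided by $\Cas(\mathbf w_+)$, is entire, $\ii\hbar$-periodic, and bounded as $\re x\to\pm\infty$. It is therefore constant, and equal to the determinant of their incoming coefficients. Since $\cD\neq0$, Proposition~\ref{prop:glue} provides solutions $\Psi_1,\ldots,\Psi_r$ whose incoming parts are the members of $\mathbf w_+$. Their Casoratian has no zeros. If we replace one of them by a solution $\psi$ without incoming terms, the Casoratian vanishes identically. So $\psi=0$ by Cramer's rule.
\end{proof}

\section{Determinants and open GW invariants}\label{sec:det}

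It remains to identify the minors of the system \eqref{eq:system} with the series $\tau_\nu$. Let $O$ and $N$ be equally long lists of outgoing and incoming modes on legs. Put
\begin{equation}\label{eq:minor}
\cD_{O,N}(\mu)=\det\begin{pmatrix}K_{ON}&K_{O\bullet}\\-K_{\bullet N}&1-K_{\bullet\bullet}\end{pmatrix}=\sum_I(-1)^{|I|}\det K_{O\sqcup I,\,N\sqcup I}.
\end{equation}
The sum is over the finite sets $I$ of internal modes, and it converges absolutely. We write $\cD_\nu$ when $O$ and $N$ are the rows and columns in \eqref{eq:main}, so that $\cD_\emptyset=\cD$.

Direct each internal mode away from the vertex at which it is outgoing. The \emph{flux} of $I$ is the sum of the corresponding directed edges. The matrix $K$ has one block for each vertex, and a term of $\cD_\nu$ vanishes unless all blocks of the submatrix are square. So only those $I$ contribute whose flux is a cycle. Such a flux is uniquely of the form $\sum n_w\partial_w$, where $w$ runs over the interior points and $\partial_w$ is the clockwise boundary of the region $w$.

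\subsection{The terms without flux}

\begin{lem}\label{lem:zero}
The terms of $\cD_\nu(\mu)$ with zero flux are $(-1)^{\sum n^\ell_j}$ times the terms of $Z_\nu(\mu)$.
\end{lem}
\begin{proof}
On a compact edge $e$, such a set $I$ contains $d$ modes $(h,m_i)$ and $d$ modes $(h,-n_i-1)$, for some $d$. This defines a partition $\nu_h=(m_1,\ldots,m_d|\,n_1,\ldots,n_d)$, and $\nu_{\bar h}=\nu_h^t$. Reorder the columns so that they are grouped by half-edges in the same way as the rows. This takes $d$ transpositions for the edge $e$, and makes the matrix block diagonal. By \eqref{eq:K}, \eqref{eq:d} and Theorem~\ref{thm:WYZ}, the block of $v$ has determinant
\[
W_{\nu_h\nu_{h^+}\nu_{h^-}}\prod_{h\in v}(-1)^{\sum_jn^h_j}\,\tq^{\,\kappa(\nu_h)r_{h^+}/2r_h}\,e^{\sigma|\nu_h|x_h/r_h}.
\]
On a leg, the last factor is $e^{-\sigma t_\ell|\nu_\ell|}$. On a compact edge, \eqref{eq:xh} gives $x_h/r_h+x_{\bar h}/r_{\bar h}=-t_e-\ii\hbar/2$, so the two last factors multiply to $(-e^{-\sigma t_e})^{|\nu_h|}$. The total sign of the edge is $(-1)^{2d}(-1)^d(-1)^{\sum m_i+\sum n_i}(-1)^{|\nu_h|}$. It equals $1$ because $|\nu_h|=d+\sum m_i+\sum n_i$.
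\end{proof}

\subsection{Changing the logarithms}
The terms with flux are obtained by varying $\mu$. Fix $w\in\cA$ and put $\mu'=\mu+2\pi\ii e_w$. We identify modes for $\mu$ and $\mu'$ when they give the same Gaussian; they then give the same WKB solution. List the half-edges with $w'_h=w$ clockwise along the boundary of the region $w$, as $h_1,\ldots,h_p$. Put
\[
\beta_{i-1}=(h_i,-1),\qquad\beta_i=(h_i^+,0).
\]
The modes $\beta_0,\ldots,\beta_p$ form a directed path, which is closed if $w$ is interior and joins two legs otherwise. Passing from $\mu$ to $\mu'$ reverses these modes and no others. (Compare the reversal of paths in planar networks \cite{P}.)

Let $k_i=K_{\beta_i\beta_{i-1}}$ and $k_w(\mu)=k_1\cdots k_p$. The number $k_i$ is $s_{h^+}B_{h^+}/s_hB_h$ for $h=h_i$, computed for the function $\Omega_{h,0}$. So \eqref{eq:ratio} gives
\begin{equation}\label{eq:kw}
k_w(\mu)=e^{\ii\Pi_w}\prod_{h:\ w'_h=w}\frac{\iota_h}{\zeta}\exp\frac{\ii(x_h+\pi\ii r_{h^-})^2}{2\hbar\,r_hr_{h^+}}.
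\end{equation}

The equations \eqref{eq:system} at $v$ express the outgoing coefficients of an element of $R_v\cV_v$ through its incoming ones, and this space is the same for $\mu$ and $\mu'$. Hence the equations $F'$ for $\mu'$ arise from those for $\mu$ by a pivot at the vertex of each $h_i$:
\begin{equation}\label{eq:pivot}
F'_{\beta_{i-1}}=-k_i^{-1}F_{\beta_i},\qquad F'_\beta=F_\beta-k_i^{-1}K_{\beta\beta_{i-1}}F_{\beta_i},
\end{equation}
where $\beta$ runs over the other modes which are outgoing at that vertex.

\begin{lem}\label{lem:J}
If $w$ is an interior point, then $-k_w(\mu)=e^{J(\mu')-J(\mu)}$.
\end{lem}
\begin{proof}
Exactly two corners of the region $w$, the leftmost and the rightmost, have $\iota_h=-\ii$. The difference of the heights over $x$ of the lines $\epsilon_h\cdot\xi=\Lambda_h$ and $\epsilon_{h^+}\cdot\xi=\Lambda_{h^+}$ is $(x_*-x)/r_hr_{h^+}$, where $x_*$ is the abscissa of their intersection. So $\sum x_*^2/2r_hr_{h^+}$ is the area $\oint y\,dx$ of the polygon bounded by these lines. It does not change when a constant is added to every $x_*$. By \eqref{eq:xh} we may thus replace $x_h$ by $x_v$ in \eqref{eq:kw}. With $V=\sum_vx_v^3/6r_hr_{h^+}r_{h^-}$ this gives
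\[
-k_w(\mu)=\zeta^{-\chi_w}e^{\ii\Pi_w}\exp\Big(\frac\ii\hbar\,\frac{\partial V}{\partial\mu_w}(\mu+\pi\ii e_w)\Big).
\]
For real $\mu$, the derivative $\partial V/\partial\mu_w$ is the area of the region $w$, which is the moment polygon of a smooth toric surface with $\chi_w$ fixed points. Increasing $\mu_w$ moves its K\"ahler class in the anticanonical direction. So $\partial^3V/\partial\mu_w^3=12-\chi_w$ by Noether's formula, and
\[
V(\mu')-V(\mu)=2\pi\ii\Big(\frac{\partial V}{\partial\mu_w}(\mu+\pi\ii e_w)-\frac{\pi^2}6(12-\chi_w)\Big).
\]
Now insert $\zeta=\exp\frac\ii{24}(\hbar+4\pi^2/\hbar)$ and compare with \eqref{eq:J}.
\end{proof}

\begin{prop}\label{prop:tau}
We have $\cD_\nu(\mu)=(-1)^{\sum n^\ell_j}\tau_\nu(\mu)$, term by term.
\end{prop}
\begin{proof}
Let $w$ be interior. Up to the sign $(-1)^{|O|}$, $\cD_\nu$ is the determinant of the equations $F_\beta$ with $\beta$ internal or in $O$, in the variables $c_\alpha$ with $\alpha$ internal or in $N$. The row operations \eqref{eq:pivot} multiply this determinant by the sign of a $p$-cycle and by $\prod(-k_i^{-1})$. Therefore
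\[
\cD_\nu(\mu)=-k_w(\mu)\,\cD_\nu(\mu').
\]

This identity holds term by term. To see it, fix one end of each compact edge and choose a number $u_\beta$ of modulus one for each internal mode. Replace $c_\beta$ by $u_\beta c_\beta$ in the equations at the fixed end, and normalize the equations again. The term $I$ of \eqref{eq:minor} is multiplied by $\prod_{\beta\in I}u_\beta^{\pm1}$, where the sign is $+$ if $\beta$ is incoming at the fixed end. The argument above still applies, with $k_w$ multiplied by $\prod_{i=1}^p u_{\beta_i}^{\pm1}$. Compare Fourier coefficients in the $u_\beta$. The term $I$ for $\mu$ equals $-k_w(\mu)$ times the term $I'$ for $\mu'$, where $I'$ is the symmetric difference of $I$ and $\{\beta_1,\ldots,\beta_p\}$. The flux of $I'$ is that of $I$ minus $\partial_w$.

By induction and Lemma~\ref{lem:J}, the terms of $\cD_\nu(\mu)$ with flux $\sum n_w\partial_w$ are $e^{J(\mu+2\pi\ii n)-J(\mu)}$ times the terms of $\cD_\nu(\mu+2\pi\ii n)$ with zero flux. We conclude by Lemma~\ref{lem:zero}.
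\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) follows from Proposition~\ref{prop:tau}, which also gives $\tau_\emptyset=\cD$. Expansions exist and are unique by Lemma~\ref{lem:indep}. If $\cD=0$, a null vector of $1-K_{\bullet\bullet}$ yields a nonzero solution without incoming terms, by Proposition~\ref{prop:glue}. If $\cD\neq0$, there is no such solution, by Proposition~\ref{prop:unique}. This proves (2). When $\cD\neq0$, these two propositions give the solutions in (3), with
\[
\mathbb S_{ON}=K_{ON}+K_{O\bullet}(1-K_{\bullet\bullet})^{-1}K_{\bullet N}.
\]
This is the Schur complement in \eqref{eq:minor}. So $\det\mathbb S_{ON}=\cD_{O,N}/\cD$, and \eqref{eq:main} follows from Proposition~\ref{prop:tau}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wave}]
For a leg $\ell$ put $\alpha=(\ell,-1)$. Consider the solution of \eqref{eq:system} with $c_\alpha=\cD(\mu)$, with no other incoming terms on legs, and with internal part $\operatorname{adj}(1-K_{\bullet\bullet})K_{\bullet\alpha}$. It is defined also when $\cD=0$. Let $\Psi_{\mu,\ell}$ be the corresponding entire function. Its coefficient at an outgoing mode $\gamma$ on a leg is $\cD_{\gamma,\alpha}$. By Proposition~\ref{prop:tau}, its expansion on the leg $\ell$ itself is
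\begin{equation}\label{eq:own}
\sum_{k\geq0}\tau_{\ell,k}(\mu)\,\psi_{\ell,k-1}(x;\mu).
\end{equation}

Now take $w=w_{\ell+1}$. Then $\beta_0=\alpha$, and $\beta_p$ becomes the mode $(\ell+1,-1)$ for $\mu'$. Let $\gamma$ be $\beta_0$ or any outgoing mode on a leg. Form the square matrix whose rows and columns are indexed by the internal modes together with $\beta_0,\beta_p,\gamma$. Its rows are the equations $F_\beta$, except that the row $\beta_0$ is the linear form $c_\gamma$. By Cramer's rule, its determinant is the coefficient of $\psi_\gamma$ in $\Psi_{\mu,\ell}$. The matrix for $\Psi_{\mu',\ell+1}$ has $c_\gamma$ in the row $\beta_p$, and its other rows are given by \eqref{eq:pivot}. So the determinant is multiplied by the sign of a $(p+1)$-cycle and by $\prod(-k_i^{-1})$. Hence
\[
\Psi_{\mu,\ell}=k_w(\mu)\,\Psi_{\mu',\ell+1}.
\]
It follows that $\Psi:=\Psi_{\mu,0}$ equals $b_\ell\Psi_{\mu^{(\ell)},\ell}$ for every $\ell$. Applying \eqref{eq:own} on each leg gives the formula.
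\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:L2}]
Both solutions are purely outgoing. On a leg $\ell$, the function $E(w/2)\psi$ is then a convergent series in Gaussians $g_{\epsilon_\ell,\Lambda}$ with
\[
\im\Lambda\geq\pi+\tfrac\hbar2\,\epsilon_\ell\wedge(w-w_\ell)\geq\pi,
\]
because $\Delta$ lies to the left of each of its sides. So it decays exponentially at both ends of $\R$.
\end{proof}

\section{Discussions}\label{sec:disc}

\subsection{The role of the mirror map}
In \cite{CLT,CCLT} the numbers $a_w/\hat a_w$, for $q=1$, are the generating functions of disks. Proposition~\ref{prop:normal} gives them a second description: the $\hat a_w$ are the coefficients which remain when the mirror curve is straightened near a pair of pants. The WKB solutions then depend on $\mu$ through the exponents $\lambda_h+2\pi\ii(m+\frac12)$, and raising $m$ by one costs a factor $e^{-\sigma t_e}$ along an edge. This explains why the Gromov-Witten partition functions are evaluated at $2\pi t_e/\hbar$. The freedom in the choice of the logarithms $\mu$ explains the sum over $n$.

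\subsection{What is not proved here}
We have defined the quantum B-periods $\Pi_w$ by the difference equation. The prediction of \cite{ACDKV} that they are derivatives of the Nekrasov-Shatashvili limit of the refined topological string is neither used nor proved. In the same way, the WKB factor in Theorem~\ref{thm:wave} is defined by \eqref{eq:WKB}, and not by refined open invariants.

Our coordinates are transverse to all edges of $\cT$. This can always be arranged by $SL_2(\Z)$, which replaces $P$ by a unitarily equivalent operator, but it excludes the special coordinates used in the examples of \cite{MZ1,FG}. We have also stayed near the large radius limit, and we have not compared $\tau_\emptyset$ with the Fredholm determinant of \cite{GHM,CGM}.

Finally, when $\sigma$ is rational the individual terms of \eqref{eq:WKB} and \eqref{eq:Z} have poles. Conjecture~\ref{conj} predicts that these cancel after the terms are suitably grouped. Our estimates treat the terms separately and do not reach those values of $\hbar$.

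\end{document}
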